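# COMPACT KÄHLER MANIFOLDS OF $\pi_1$-GENERAL TYPE: STRUCTURE AND PLURIGENERA

Claude

*Autonomous unpublished manuscript*

## 0 - Introduction.

Throughout, $X$ is a connected compact Kähler manifold, with universal cover $\widetilde X$, Kodaira dimension $\kappa(X)$ and plurigenera $P_m(X)$. Fibrations are surjective with connected fibres. "General" means outside a countable union of proper analytic subsets. An *étale model* of $X$ is a compact Kähler manifold bimeromorphic to a finite étale cover of $X$.

Following Campana and Zhang [CZ], $X$ is of **$\pi_1$-general type** if some point of $\widetilde X$ lies on no irreducible compact analytic subset of positive dimension.

**Conjecture 0** ([CZ]; [K93] for projective $X$)**:** *If $X$ is of $\pi_1$-general type, then $\kappa(X)\ge 0$. Moreover, on a manifold bimeromorphic to a finite étale cover of $X$, the Iitaka fibration is a smooth family of complex tori, whose base is projective, of general type and of $\pi_1$-general type.*

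The main theorem of [CZ] is the three-dimensional case. For projective $X$, Kollár's theorem [K93, 6.3] reduces the conjecture to the existence of good minimal models. Linear fundamental groups are treated in [CCE].

A recent preprint of OpenAI [O] proves Campana's abelianity conjecture, and deduces Conjecture 0 for special $X$, in particular when $\kappa(X)=0$. For projective $X$, its result can be combined with Kollár's theorem.

We prove the conjecture for all compact Kähler manifolds, as a classification. A *flat torus bundle* is obtained from the Jacobian family of a variation of Hodge structure by regluing along locally constant translations (see §1).

**Theorem 0:** *Conjecture 0 holds in every dimension. More precisely, $X$ is of $\pi_1$-general type if and only if some finite étale cover $X'$ of $X$ is bimeromorphic to a flat torus bundle $p:B\to Y$, where $Y$ is a projective manifold of general type and of $\pi_1$-general type. In that case $p$ is the Iitaka fibration of $B$.*

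Part of this structure is present without any hypothesis on $X$ or on its fundamental group. The core and the $\Gamma$-reduction are recalled in §2.

**Theorem 1:** *Every compact Kähler manifold $X$ has an étale model $X'$ such that:*

1. *The fibration of $X'$ induced by the core of $X$ factors as $X'\xrightarrow{h}B\xrightarrow{p}Y$. Here $p$ is a flat torus bundle over a projective manifold, and the fundamental group of the general fibre of the fibration $h$ has finite image in $\pi_1(X')$.*
2. *The base of the $\Gamma$-reduction of $X'$ is bimeromorphic to a flat torus bundle over a projective manifold.*

We also make the assertion $\kappa(X)\ge0$ quantitative, by estimating every plurigenus $P_m$, $m\geq 2$, from both sides.

**Theorem 2:** *Let $X$ and $X'$ be as in Theorem 0; if $X$ is of general type, one may take $X'=X$. Put $k=\kappa(X)$ and $v=\limsup_m k!\,P_m(X')/m^k$. Then, for every $m\ge2$:*
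$$\frac{v}{k!}\,(m-1)^k\ \le\ P_m(X')\ \le\ \frac{v}{k!}\,m^k .$$
*Hence $P_2(X')\ge1$, $v\ge k!/2^k$ and $P_m(X')\ge\big(\frac{m-1}{2}\big)^k$. In particular, $P_4(X')=1$ if and only if $X'$ is bimeromorphic to a torus.*

The upper bound is optimal for all $k$ and $m$ (see 5.3). We do not claim this for the lower bound. For $X$ of general type, Kollár [K95] obtained $P_2\ge1$ and $P_4\ge2$.

**Corollary 3:** *Assume that $\widetilde X$ contains no compact analytic subset of positive dimension; for example, $X$ is aspherical or $\widetilde X$ is Stein. Then a finite étale cover of $X$ is isomorphic to a flat torus bundle over a projective manifold with ample canonical bundle.*

Theorems 0 and 1 and Corollary 3 depend on [O], through the single statement 2.1(3). Sections 3, 4 and 5 do not use it. In particular, Theorem 2 for manifolds of general type is independent of [O].

The geometric step is Proposition 2.2. Its treatment of monodromy follows [K93] and [CZ]. When the fibres are tori, it is close to Nakayama's work [N] on Kähler torus fibrations, which we do not use. Jiang and Li [JL] have recently studied such fibrations at the level of fundamental groups.

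Theorem 2 rests on an inequality for $L^2$ sections. For maximal Albanese dimension, inequalities of this kind come from Pardini's covering trick ([P], [Ba]). Our groups may have no finite quotients, and we replace finite covers by sparse random subsets of the universal cover.

## §1 - FLAT TORUS BUNDLES.

**1.1 Definition:** Let $Y$ be a projective manifold. A *variation* on $Y$ is a local system $V$ of free $\mathbb Z$-modules of rank $2g$, carrying a variation of Hodge structure of types $(-1,0),(0,-1)$ with a real polarisation. The polarisation need not be rational. We write $\Lambda$ for a fibre of $V$, and put
$$W=\Lambda\otimes\mathbb R,\qquad E=(V\otimes\mathcal O_Y)/F^0,\qquad \lambda=\det E^* .$$
By Griffiths' curvature formula, $\lambda$ is nef.

The family of complex tori $J=E/V$ is diffeomorphic over $Y$ to $V_{\mathbb R}/V$, and the flat local sections of $V_{\mathbb R}$ give holomorphic sections of $J$. Let $\xi\in H^1(Y,V_{\mathbb R})$ be represented by a Čech cocycle $(\xi_{ij})$ on a cover $(U_i)$. Gluing the $J|_{U_i}$ by the translations $\xi_{ij}$ gives the **flat torus bundle** $p:B(V,\xi)\to Y$.

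The monodromy of $V$ and the class $\xi$ together define the *holonomy* $\rho:\pi_1(Y)\to W\rtimes GL(\Lambda)$.

**1.2 Lemma:** *Let $B=B(V,\xi)$.*

1. *$B$ is Kähler, and $K_B=p^*(K_Y+\lambda)$.*
2. *$\widetilde B$ is diffeomorphic to $\widetilde Y\times W$. The fibres over $\widetilde Y$ are complex affine spaces, the slices $\widetilde Y\times\{w\}$ are holomorphic sections, and $W$ acts by biholomorphisms. The lattice $\Lambda$ injects into $\pi_1(B)$.*
3. *$B$ is of $\pi_1$-general type if and only if $Y$ is.*

**Proof:** In flat trivialisations the polarisation is a constant $2$-form. It therefore defines a closed form on $B$. This form is Kähler on the fibres, and its kernel is tangent to the flat sections, which are holomorphic. So it is a semipositive $(1,1)$-form, and adding a Kähler form from $Y$ makes it Kähler. The formula for $K_B$ follows from $T_{B/Y}=p^*E$.

Assertion 2 holds because the holonomy is trivial over $\widetilde Y$.

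A compact subvariety of $\widetilde Y$ lifts to every slice. Conversely, a positive-dimensional compact subvariety of $\widetilde B$ has positive-dimensional image in $\widetilde Y$. This gives assertion 3. $\square$

**1.3 Lemma:** *Let $Y^*\subset Y$ be a dense Zariski open subset.*

1. *A meromorphic map from a manifold to $J$ is holomorphic if its composite with $J\to Y$ is.*
2. *A variation on $Y^*$ extends to $Y$ if its local system does.*
3. *Let $f:X\to Y$ be a holomorphic fibration, smooth over $Y^*$, and put $X^*=f^{-1}(Y^*)$. Let $\sigma$ be a homomorphism from $\pi_1(Y^*)$ to a torsion-free group. If $\sigma\circ f_*$, defined on $\pi_1(X^*)$, factors through $\pi_1(X)$, then $\sigma$ factors through $\pi_1(Y)$.*

**Proof:** 1. Locally, resolve the map by blowing up smooth centres. The fibres of the resolution are connected by chains of rational curves, and a torus contains none.

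2. Locally, the period map takes its values in the Siegel disc $\{Z={}^tZ,\ \|Z\|<1\}$. It extends by Riemann's theorem. The extension stays in the disc, by the maximum principle for $\|Z\|$.

3. Let $D$ be a divisorial component of $Y\setminus Y^*$. Take a meridian around a component of $f^{-1}(D)$ dominating $D$. It is trivial in $\pi_1(X)$, and it maps to a positive power of a meridian $\gamma$ of $D$. So $\sigma(\gamma)$ has finite order, and is trivial. Such meridians normally generate the kernel of $\pi_1(Y^*)\to\pi_1(Y)$. $\square$

## §2 - REDUCTION TO THE CORE.

This section deduces Theorems 0 and 1 from Proposition 2.2, whose proof is postponed to §3. For an irreducible subvariety $Z\subset X$, we denote by $\pi_1(Z)_X$ the image in $\pi_1(X)$ of the fundamental group of a resolution of $Z$.

**2.0 The $\Gamma$-reduction** ([C94, 3.5, 3.6], [CCE, 2.1]; [K93] in the projective case). Let $H$ be a normal subgroup of $G=\pi_1(X)$. There is a meromorphic fibration of $X$, unique up to bimeromorphic equivalence, which contracts a subvariety $Z$ through a general point exactly when $\pi_1(Z)_X$ has finite image in $G/H$. For $H=1$ this is the $\Gamma$-reduction.

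The manifold $X$ is of $\pi_1$-general type exactly when its $\Gamma$-reduction is bimeromorphic. This property is shared by all étale models. When it holds, the positive-dimensional compact subvarieties of $\widetilde X$ lie over a countable union of proper analytic subsets of $X$.

**2.1 The core.** We use the following facts about special manifolds in the sense of Campana.

1. After modifying $X$, there is a holomorphic fibration $c:X\to C$, the *core*, onto a projective manifold of some dimension $k\ge 0$. Its general fibre is special, and the saturation of $c^*K_C$ in $\Omega^k_X$ has Iitaka dimension $k$ ([C04, 3.3, 5.8]).
2. Étale models of special manifolds are special. The Albanese map of a special manifold is surjective with connected fibres ([C04, §5]).
3. A special compact Kähler manifold has virtually abelian fundamental group ([O, Theorem 1.1]).

**2.2 Proposition:** *Let $f:X\to Y$ be a holomorphic fibration onto a projective manifold, with general fibre $F$. Assume that:*

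*(a) $\pi_1(F)_X$ is virtually abelian;*

*(b) the Albanese map of each finite étale cover of $F$ is surjective with connected fibres.*

*Then there are an étale model $X'$ and holomorphic fibrations $X'\xrightarrow{h}B\xrightarrow{p}Y'$ such that:*

1. *$p\circ h$ is bimeromorphic to the Stein factorisation of $X'\dashrightarrow Y$.*
2. *$Y'$ is a projective manifold, and $B=B(V,\xi)$, where the monodromy group of $V$ is torsion-free.*
3. *If $F'$ is the general fibre of $p\circ h$, the kernel of $h_*:\pi_1(F')\to\Lambda$ has finite image in $\pi_1(X')$.*

**2.3 Proof of Theorem 1, assertion 1.** By 2.1, Proposition 2.2 applies to the core. The fundamental group of a general fibre of $h$ maps into the kernel in 2.2(3). $\square$

**2.4 Proof of Theorem 0.** Let $X$ be of $\pi_1$-general type, and take $X'\to B\to Y$ as in 2.3. By 2.0, the general fibre of $h$ is a point, so $h$ is bimeromorphic. By 1.2, $Y$ is of $\pi_1$-general type.

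Put $k=\dim Y=\dim C$. Consider the sections of $(\Omega^k_X)^{\otimes m}$ which lie generically in $c^*K_C^{\otimes m}$. By 2.1(1), they form a space whose dimension grows like $m^k$ for $m$ sufficiently divisible.

Pull these sections back by the generically finite map $B\dashrightarrow X$. They extend holomorphically to $B$ by Hartogs' theorem, and lie generically in $p^*K_Y^{\otimes m}$. Since $p$ is a submersion, this is a subbundle of $(\Omega_B^k)^{\otimes m}$, so they lie in it everywhere. Thus $Y$ is of general type.

It follows that $K_Y+\lambda$ is big. By 1.2, $\kappa(X)=\kappa(B)=k\ge0$, and $p$ is the Iitaka fibration. The converse implication is 1.2(3). $\square$

**2.5 Proof of Theorem 1, assertion 2.** Take $X'\to B\to Y$ as in 2.3. Put $G=\pi_1(X')$ and $H=\pi_1(F')_{X'}$, a normal subgroup of $G$. Let $X'\dashrightarrow Z$ be the reduction attached to $G/H$. It contracts $F'$, so it factors through $Y$, and $Z$ is Moishezon. After modifications, $Z$ is a projective manifold and all these maps are holomorphic.

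By 2.2(2), the holonomy $\rho$ has torsion-free image. Viewed on $G$, it kills $H$. It is therefore finite, hence trivial, on the fundamental group of the general fibre of $X'\to Z$. By the homotopy sequence over the smooth locus and 1.3(3), it factors through $\pi_1(Z)$.

The period map is then constant on the smooth fibres of $Y\to Z$, since these are compact and connected, with trivial monodromy. By 1.3(2), $B$ is the pull-back of a flat torus bundle $B_Z\to Z$. We check that the fibration $X'\to B_Z$ is the $\Gamma$-reduction.

Let $\Pi\subset G$ be the image of the fundamental group of its general fibre. Then $\Pi\cap H$ has finite index in $\Pi$, and maps trivially to $\pi_1(B_Z)$. The map $H\to\pi_1(B_Z)$ has finite kernel, by 2.2(3) and 1.2(2). So $\Pi$ is finite.

Conversely, consider a subvariety through a general point whose fundamental group has finite image in $G$. It maps into one fibre of $B_Z\to Z$. Its fundamental group has finite, hence trivial, image in the lattice $\Lambda$. So the map to this torus is constant. $\square$

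## §3 - PROOF OF 2.2.

**3.0 Situation.** We may modify $X$ and $Y$. We may also replace $X$ by a finite étale cover, and $f$ by a smooth model of its Stein factorisation. These operations preserve (a) and (b).

We denote by $Y^*$ a dense Zariski open subset over which $f$ is smooth, and put $X^*=f^{-1}(Y^*)$ and $G=\pi_1(X)$. The subgroup $H=\pi_1(F)_X$ is normal in $G$, because $\pi_1(X^*)\to G$ is onto.

The difficulty is that $f$ may have multiple fibres and no global multisection. We shall use local multisections to map $X$ to a smooth family of tori, and then correct this map by an isogeny.

**3.1 The fibre group.** Choose a characteristic free abelian subgroup $H_0\subset H$ of finite index. Replace $G$ by the inverse image of the level $3$ congruence subgroup of $GL(H_0)$, which is torsion-free.

The image of $H$ in $GL(H_0)$ is finite, so the new fibre group centralises $H_0$. Its centre thus has finite index. By Schur's theorem, we may now assume that **$[H,H]$ is finite**.

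**3.2 The monodromy.** Let $K$ be the kernel of $\pi_1(X^*)\to G$. Let $N\subset H_1(F,\mathbb Q)$ be spanned by the elements $\gamma a-a$, for $\gamma\in K$ and $a\in H_1(F,\mathbb Q)$.

**3.2.1 Lemma:** *$N$ defines a subvariation of Hodge structure over $Y^*$, and maps to zero in $H^{ab}\otimes\mathbb Q$.*

**Proof:** The map $H_1(F,\mathbb Z)\to H^{ab}$ carries monodromy to conjugation, and $K$ acts trivially on $H$. This gives the second assertion.

A Kähler class on $X$ gives a real polarisation of the variation formed by the $H_1(X_y)$. By [D, 1.12, 1.13], its complex local system is a direct sum $\bigoplus S_i\otimes M_i$, with the $S_i$ irreducible and pairwise non-isomorphic, and each summand $S_i\otimes M_i$ is compatible with the Hodge decomposition.

Since $K$ is normal, the span of the $\gamma a-a$ in $S_i$ is a subrepresentation. It is therefore $0$ or $S_i$. So $N_{\mathbb C}$ is a sum of some of the $S_i\otimes M_i$. $\square$

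Let $\Lambda$ be the image of $H_1(F,\mathbb Z)$ in $H_1(F,\mathbb Q)/N$, and let $V$ be the corresponding variation on $Y^*$. By 3.1 and 3.2.1:

(3.2.2) *The kernel of $\pi_1(F)\to\Lambda$ has finite image in $G$.*

The group $K$ acts trivially on $\Lambda$, so the monodromy factors through a map $G\to GL(\Lambda)$ which is trivial on $H$. Pass to the level $3$ cover and pull $V$ back. This leaves $F$ unchanged and makes the monodromy group torsion-free.

By Hironaka's flattening theorem [H], we may also assume that $f$ factors as $X\to X_1\to Y$, where the first map is a modification and the second is equidimensional. By 1.3(3) and 1.3(2), **$V$ extends to a variation on $Y$**. Let $J\to Y$ be its family of tori.

For $y\in Y^*$, let $\mathcal A_y$ be the set of holomorphic maps $\alpha:X_y\to J_y$ inducing the quotient map $H_1(X_y,\mathbb Z)\to V_y$. They are the translates of the Albanese map followed by the quotient by a subtorus. For general $y$, they are surjective with connected fibres, by (b).

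If $\Lambda=0$ or if $Y$ is a point, the proposition is now proved. We exclude these cases.

**3.3 Lemma:** *The map $\delta:X^*\times_{Y^*}X^*\to J$ given by $\delta(x,x')=\alpha(x)-\alpha(x')$, for $\alpha\in\mathcal A_{f(x)}$, is meromorphic. That is, the closure of its graph in $X\times X\times J$ is analytic.*

**Proof:** We argue as for the relative Albanese map in [C85]. The manifold $X\times J$ is compact Kähler, by 1.2. Let $\mathcal C\to Y$ be the space of its cycles contained in some $X_y\times J_y$. The irreducible components of $\mathcal C$ are compact [F].

The $\mathcal A_y$ form a connected manifold, proper over $Y^*$. The graphs of their elements thus form an irreducible closed analytic subset $\mathcal A$ of $\mathcal C|_{Y^*}$. This subset is also open: a cycle close to such a graph is again the graph of a holomorphic map, with the same action on $H_1$. So $\overline{\mathcal A}$ is a component of $\mathcal C$.

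The set of all $(a,x,u,x',u')$, where $a\in\overline{\mathcal A}$ and both $(x,u)$ and $(x',u')$ lie on the cycle $a$, is compact and analytic. So is its image under the map to $(x,x',u-u')$. Over $Y^*$, this image is the graph of $\delta$. $\square$

**3.4 Lemma:** *There are an integer $m>0$, a holomorphic $J$-torsor $T\to Y$, and a holomorphic map $\Psi:X\to T$ over $Y$, whose restriction to a general fibre is $m\alpha$ up to translation.*

**Proof:** Fix $y\in Y$ and a point $x\in X_1$ over $y$. In a local embedding, cut $X_1$ by a general linear subspace through $x$ of codimension $\dim F$. As $X_1\to Y$ is equidimensional, we obtain a germ of pure dimension $\dim Y$, finite over a neighbourhood $U$ of $y$. None of its components lies in the centre of the modification $X\to X_1$.

Its strict transform $S\subset f^{-1}(U)$ is proper and generically finite over $U$, of some degree $m_U$. On general fibres, put
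$$\Psi_U(x)=\sum_{s\in S\cap X_{f(x)}}\delta(x,s)=m_U\,\alpha(x)-\sum_s\alpha(s).$$
This is the trace of a meromorphic map along a proper generically finite map. It is therefore meromorphic on $f^{-1}(U)$, and holomorphic by 1.3(1).

Cover $Y$ by finitely many such $U_i$. Let $m$ be a common multiple of the $m_{U_i}$, and put $\Psi_i=(m/m_{U_i})\Psi_{U_i}$. The difference $\Psi_i-\Psi_j$ is constant on general fibres. It comes from a meromorphic section $t_{ij}$ of $J$ over $U_i\cap U_j$, which is holomorphic by 1.3(1). The cocycle $(t_{ij})$ defines $T$, and the $\Psi_i$ glue to $\Psi$. $\square$

For torsors whose total space is Kähler, the next lemma is known; see [Cl].

**3.5 Lemma:** *After replacing $m$ by a multiple, $T\cong B(V,\xi)$ for some $\xi\in H^1(Y,V_{\mathbb R})$.*

**Proof:** Let $\mathcal J$ be the sheaf of holomorphic sections of $J$. The sequence $0\to V\to E\to\mathcal J\to0$ attaches to $T$ a class $c\in H^2(Y,V)$. We first show that $c$ is torsion.

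Let $\omega$ be a Kähler form on $X$, and put $r=\dim X-\dim T$. Consider $\Psi_*[\omega^{r+1}]\in H^2(T,\mathbb R)$. For general $y$, the map $\Psi$ is transverse to $T_y$, so this class restricts to $(\Psi_y)_*[\omega^{r+1}|_{X_y}]$ on $T_y$. If $\zeta_1,\dots,\zeta_{g-1}$ are independent holomorphic $1$-forms on $T_y$, then
$$\int_{X_y}\omega^{r+1}\wedge\Psi_y^*\Big(\bigwedge_j i\,\zeta_j\wedge\bar\zeta_j\Big)>0,$$
because $\Psi_y$ is surjective. So the restricted class is positive definite.

Choose a smooth translation-invariant connection form $\theta$ on $T$, with values in $V_{\mathbb R}$. Its curvature $R$ represents $\pm c$ in $H^2(Y,V_{\mathbb R})$. Represent $\Psi_*[\omega^{r+1}]$ by a closed form, and average it over the locally defined flat translations. The result is a closed form
$$\tfrac12\eta(\theta,\theta)+\langle\beta,\theta\rangle+\gamma .$$
Here $\eta$ is a section of $\bigwedge^2V_{\mathbb R}^*$, $\beta$ is a $V_{\mathbb R}^*$-valued $1$-form on $Y$, and $\gamma$ is a $2$-form on $Y$.

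Closedness gives $\nabla\eta=0$ and $\eta(R,\cdot)=\pm\nabla\beta$. We have just seen that $\eta$ is non-degenerate. Hence $R$ is exact, and $c$ is torsion.

Multiplying $m$ by an integer multiplies $c$ by the same integer, so we may assume $c=0$. The class of $T$ then comes from $H^1(Y,E)$.

By Deligne's theorem [Z, §2], $H^1(Y,V_{\mathbb R})$ carries a Hodge structure of types $(-1,1),(0,0),(1,-1)$, and its natural map to $H^1(Y,E)$ is the projection to the component of type $(-1,1)$. This map is onto, since a class $a$ of that type is the image of $a+\bar a$. $\square$

**3.6 End of the proof.** Put $B_0=B(V,\xi/m)$. Multiplication by $m$ is a finite étale map $B_0\to T$. Let $X'$ be a connected component of $X\times_TB_0$. It is a finite étale cover of $X$.

On a general fibre $F$, the map $\Psi=m\alpha+\text{const}$ lifts to $B_0$, and each lift is a translate of $\alpha$. So the inverse image of $F$ in $X'$ is a disjoint union of copies of $F$, each mapped to $B_0$ by a translate of $\alpha$.

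Let $Y'$ be a projective resolution of the base of the Stein factorisation of $X'\to Y$, and put $B=B_0\times_YY'$. After modifying $X'$, we get a holomorphic map $h:X'\to B$. On the general fibre over $Y'$ it is a translate of $\alpha$. Thus $h$ is a fibration, and assertion 3 is (3.2.2). $\square$

## §4 - $L^2$ SECTIONS AND VOLUMES.

**4.0 Situation.** Here $Y$ is a projective manifold of $\pi_1$-general type and of dimension $k\ge1$. The group $\Gamma=\pi_1(Y)$ is infinite. We fix a fundamental domain $\mathcal D\subset\widetilde Y$, and lift all smooth metrics from $Y$.

For a line bundle $N$ on $Y$, let $\mathcal H(N)$ be the Hilbert space of $L^2$ holomorphic sections of its lift to $\widetilde Y$. By the mean value inequality, these sections are bounded and tend to $0$ at infinity.

If $(e_i)$ is an orthonormal basis, the Bergman function $\sum|e_i|^2$ is smooth and $\Gamma$-invariant. Its integral over $\mathcal D$ is the von Neumann dimension $h_{(2)}(N)$. As usual, $\operatorname{vol}(N)=\limsup_j k!\,h^0(jN)/j^k$.

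**4.1 Theorem:** *For any line bundle $N$ and any big line bundle $L$ on $Y$:*
$$h_{(2)}(N)\le\frac{\operatorname{vol}(N)}{k!},\qquad h^0(K_Y+L)\ge\frac{\operatorname{vol}(L)}{k!}.$$

Both are equalities for ample bundles on abelian varieties. The proof is completed in 4.7.

**4.2 Two standard facts.** We write singular metrics as $h_0e^{-\varphi}$, with $h_0$ a lifted smooth metric. We say that $\varphi$ has a *pole of order $\ge\nu$* at $x$ if $\varphi\le\nu\log|z-x|^2+O(1)$ near $x$. Its multiplier ideal then satisfies $\mathcal I(\varphi)_x\subset\mathfrak m_x^{\lfloor\nu\rfloor-k+1}$, for $\nu\ge k$.

(4.2.1) *Suppose $L\sim_{\mathbb Q}A+\Delta$, with $A$ an ample $\mathbb Q$-divisor and $\Delta\ge0$ having simple normal crossing support and $\lfloor\Delta\rfloor=0$. Then $h^0(K_Y+L)=h_{(2)}(K_Y+L)$.*

This is Atiyah's index theorem [A], combined with the Kawamata–Viehweg vanishing theorem and its $L^2$ version ([CD], [E]).

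(4.2.2) *Suppose the lift of $L$ has a singular metric with $\varphi$ bounded above, whose curvature dominates a lifted Kähler form. Let $x$ be an isolated zero of $\mathcal I(\varphi)$. Then any germ of section at $x$ is congruent modulo $\mathcal I(\varphi)_x$ to an element of $\mathcal H(K_Y+L)$ which belongs to $\mathcal I(\varphi)$ at all other points.*

To see this, cut off the germ and solve $\bar\partial$ with weight $\varphi$ on the complete Kähler manifold $\widetilde Y$ [De]. The solution is $L^2$ for $h_0$ because $\varphi$ is bounded above.

The next lemma is where the hypothesis on $Y$ is used. The idea of creating poles at arbitrarily small cost on such a cover goes back to Takayama [T].

**4.3 Lemma:** *Let $A$ be an ample $\mathbb Q$-divisor and $\nu>0$. Let $x\in\widetilde Y$ lie on no positive-dimensional compact subvariety. Then the lift of $A$ has a singular metric whose curvature dominates a lifted Kähler form, and whose weight is bounded above, is smooth on a punctured neighbourhood of $x$, and has a pole of order $\ge\nu$ at $x$.*

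**Proof:** For $j$ large and divisible, $\mathcal H(jA)$ has no base point, by (4.2.2) applied to cut-off logarithmic poles. Its Bergman function is then at least some $b>0$.

The sections vanishing to order $\ge q$ at $x$ form a closed subspace of finite codimension. Let $Z$ be their common zero set, and let $e_1,\dots,e_r$ be an orthonormal basis of the orthogonal complement. On $Z$ we have $\sum_{i\le r}|e_i|^2\ge b$. Since each $e_i$ tends to $0$ at infinity, $Z$ is compact. So $x$ is isolated in $Z$.

Choose finitely many sections $s_i$ in this subspace having $x$ as an isolated common zero. Put the weight $\frac1{2j}\log\sum|s_i|^2$ on $\frac12A$, and a smooth positively curved metric on the other half. It suffices to take $q\ge2j\nu$. $\square$

**4.4 Lemma:** *If $\mathcal H(N)\ne0$, then on every sufficiently high smooth modification $\mu:Y'\to Y$ one has $\mu^*N=M+D$, with $D$ effective, $M$ nef and $h_{(2)}(M)\ge h_{(2)}(N)$.*

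**Proof:** The base ideal of $\mathcal H(N)$ is coherent and $\Gamma$-invariant, so it comes from $Y$. Take $\mu$ transforming it into an invertible ideal $\mathcal O(-D)$, and put $M=\mu^*N-D$.

Pulling back and dividing by the equation of $D$ gives an injective equivariant map $\mathcal H(N)\to\mathcal H(M)$. It is bounded: these operations are locally continuous on holomorphic functions, and we sum the estimates over the translates of finitely many charts. So $h_{(2)}(M)\ge h_{(2)}(N)$.

Finally, $\mathcal H(M)$ has no base point, so its Bergman function defines a smooth semipositive metric on $M$. $\square$

**4.5 Random subsets of $\widetilde Y$.** Fix coordinate balls $U\Subset U'\subset\widetilde Y$, with $U'$ disjoint from its other translates, and fix $t\in(0,1]$. Let $u=(u_\gamma)_{\gamma\in\Gamma}$ be independent random variables. Each is "absent" with probability $1-t$, and is otherwise uniformly distributed in $U$. The random set
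$$S=\{\gamma u_\gamma:\ u_\gamma\text{ is present}\}$$
has a $\Gamma$-invariant law. Since $\Gamma$ is infinite, every $\Gamma$-invariant event has probability $0$ or $1$.

Put $r(q)=\binom{q+k-1}{k}$. Trivialise $N$ on $U'$, and define
$$\operatorname{ev}_u^{N,q}:\mathcal H(N)\to\ell^2(\Gamma,\mathbb C^{r(q)})$$
as follows. Its $\gamma$-component consists of the Taylor coefficients of order $<q$ of $\gamma^*s$ at $u_\gamma$, and is $0$ if $u_\gamma$ is absent. This operator is bounded, by Cauchy's estimates, and depends measurably and equivariantly on $u$. Its range lies in the subspace $\mathcal R_u$ of vectors supported on the present indices.

**4.5.1 Lemma:** *If $\operatorname{ev}_u^{N,q}$ is almost surely injective, then $h_{(2)}(N)\le t\,r(q)$. If its range is almost surely dense in $\mathcal R_u$, then $h_{(2)}(N)\ge t\,r(q)$.*

**Proof:** We use the mass transport principle (see [BLPS]). Let $I_u$ be the partial isometry in the polar decomposition of $\operatorname{ev}_u^{N,q}$, extended by zero to all $L^2$ sections. Using the Hilbert–Schmidt norm, put
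$$a(\gamma,\gamma')=\mathbb E\,\|\mathbf 1_{\gamma}\,I_u\,\mathbf 1_{\gamma'\mathcal D}\|_{HS}^2 .$$
This function is invariant under the diagonal action of $\Gamma$. Hence $\sum_\gamma a(\gamma,e)=\sum_\gamma a(e,\gamma)$, where $e$ is the unit of $\Gamma$. In other words:
$$\mathbb E\operatorname{Tr}(\mathbf 1_{\mathcal D}I_u^*I_u\mathbf 1_{\mathcal D})=\mathbb E\operatorname{Tr}(\mathbf 1_eI_uI_u^*\mathbf 1_e).$$
The left side is at most $h_{(2)}(N)$, with equality in the injective case. The right side is at most $t\,r(q)$, with equality in the case of dense range. $\square$

**4.6 Proposition:** *Let $L,N$ be line bundles and $c>0$ a rational number such that $L-cN$ is big. Then*
$$h^0(K_Y+L)\ \ge\ c^k\,h_{(2)}(N).$$

**Proof:** We may assume $h_{(2)}(N)>0$. A modification does not change $h^0(K_Y+L)$. So we may write $N=M+D$ as in 4.4, and $L-cN\sim_{\mathbb Q}A+D'$, with $A$ ample, $D'\ge0$, and $D+D'$ having simple normal crossing support. Put
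$$L'=L-\lfloor cD+D'\rfloor\ \sim_{\mathbb Q}\ cM+A+\Delta,$$
where $\Delta$ is the fractional part of $cD+D'$. By (4.2.1),
$$h^0(K_Y+L)\ge h^0(K_Y+L')=h_{(2)}(K_Y+L').$$
It is therefore enough to show that $h_{(2)}(K_Y+L')\ge c^kh_{(2)}(M)$.

Fix $0<\varepsilon<1$ and a large integer $q$. Use the random set $S$ of 4.5 with
$$t=(1-\varepsilon)\,h_{(2)}(M)/r(q).$$
By 4.5.1, $\operatorname{ev}_u^{M,q}$ is not almost surely injective. Injectivity is an invariant event, so the kernel is almost surely non-zero.

Fix $\gamma\in\Gamma$. Consider the sections in $\mathcal H(M)$ vanishing to order $\ge q$ at all points of $S$ of index different from $\gamma$. They form an almost surely non-zero space, which does not depend on $u_\gamma$. Its common zero set has measure zero. So do the lift of $\Delta$ and, by 2.0, the union of the positive-dimensional compact subvarieties of $\widetilde Y$.

By Fubini's theorem, the following hold almost surely for every $x\in S$:

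- some $s_x\in\mathcal H(M)$ satisfies $s_x(x)\ne0$ and vanishes to order $\ge q$ on $S\setminus\{x\}$;
- $x$ does not lie over $\Delta$, and satisfies the hypothesis of 4.3.

Let $\psi_x$ be the weight on $A$ given by 4.3 with $\nu=cq$. Let $\sigma_\Delta$ be the canonical (multivalued) section of $\Delta$. On the lift of $L'$, consider the weight
$$\varphi_x=c\log|s_x|^2+\psi_x+\log|\sigma_\Delta|^2 .$$
It is bounded above, and its curvature dominates a lifted Kähler form. It has a pole of order $\ge cq$ at every point of $S$, and the pole at $x$ is isolated.

Put $q'=\lfloor cq\rfloor-k+1$. By (4.2.2), every jet of order $<q'$ at $x$ is realised by an element of $\mathcal H(K_Y+L')$ vanishing to order $\ge q'$ on $S\setminus\{x\}$. So the range of $\operatorname{ev}_u^{K_Y+L',q'}$ contains all finitely supported vectors of $\mathcal R_u$. By 4.5.1,
$$h_{(2)}(K_Y+L')\ \ge\ t\,r(q')=(1-\varepsilon)\,\frac{r(q')}{r(q)}\,h_{(2)}(M).$$
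As $q\to\infty$, the ratio $r(q')/r(q)$ tends to $c^k$. Then let $\varepsilon\to0$. $\square$

**4.7 Proof of 4.1.** Let $A$ be an ample line bundle. Apply 4.6 with $L=jN+A$ and $c=j$:
$$j^kh_{(2)}(N)\le h^0(K_Y+A+jN)\le h^0(jN)+O(j^{k-1}).$$
Letting $j\to\infty$ gives the first inequality.

Now let $L$ be big and $\varepsilon>0$ small and rational. By Fujita approximation [L, 11.4.4], after a modification we have $L\sim_{\mathbb Q}A+D$, with $D\ge0$, $A$ an ample $\mathbb Q$-divisor and $A^k\ge\operatorname{vol}(L)-\varepsilon$.

For $j$ large and divisible, $jA-K_Y$ is ample, so $h_{(2)}(jA)=h^0(jA)$ by (4.2.1). Apply 4.6 with $N=jA$ and $c=(1-\varepsilon)/j$, and let $j\to\infty$. We get $h^0(K_Y+L)\ge(1-\varepsilon)^kA^k/k!$. Let $\varepsilon\to0$. $\square$

## §5 - PROOF OF THEOREM 2.

Let $X'$ be bimeromorphic to $B\to Y$ as in Theorem 0. If $X$ is of general type, take $B=Y=X$. If $k=0$, then $B$ is a torus and there is nothing to prove.

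Assume $k\ge1$, and put $D=K_Y+\lambda$. By 1.2, $P_m(X')=h^0(Y,mD)$ and $v=\operatorname{vol}(D)>0$. Fix $m\ge2$, and write
$$mD=K_Y+L,\qquad L=(m-1)D+\lambda .$$

**5.1 The lower bound.** Since $\lambda$ is nef, $L$ is big and $\operatorname{vol}(L)\ge(m-1)^kv$. Apply the second inequality of 4.1.

**5.2 The upper bound.** We may replace $Y$ by a modification and $B$ by its pull-back. So assume that $|mD|=|M|+F$, with $|M|$ free and $F$ the fixed part. Assume also that $D\sim_{\mathbb Q}A+F'$, with $A$ ample, $F'\ge0$, and $F+F'$ having simple normal crossing support.

For a small rational $\varepsilon>0$, put $a=(m-1-\varepsilon)/m<1$. Then
$$L\sim_{\mathbb Q}(aM+\varepsilon A+\lambda)+(aF+\varepsilon F').$$
The first bracket is ample, and $Z=\lfloor aF+\varepsilon F'\rfloor$ satisfies $0\le Z\le F$. By (4.2.1) and the first inequality of 4.1,
$$P_m(X')=h^0(mD-Z)=h_{(2)}(mD-Z)\le\frac{\operatorname{vol}(mD)}{k!}=\frac{v\,m^k}{k!}.$$

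The lower bound shows that $P_2(X')$ is a positive integer. The upper bound for $m=2$ then gives $v\ge k!/2^k$. Substituting this in the lower bound gives $P_m(X')\ge((m-1)/2)^k$. In particular, $P_4(X')>1$ when $k\ge1$. $\square$

**5.3 Example:** Let $Y$ be a compact curve of genus $g(Y)\ge2$ carrying a variation $V$ with $\deg\lambda>0$, for instance a compact Shimura curve. For $B=B(V^{\oplus j},0)$ we have
$$v=2g(Y)-2+j\deg\lambda,\qquad P_m(B)=mv-(g(Y)-1).$$
So $P_m(B)/mv\to1$ as $j\to\infty$. The products $B^k$ show that the upper bound in Theorem 2 cannot be multiplied by any constant smaller than $1$, for any $k$ and $m$.

## §6 - PROOF OF COROLLARY 3.

Take a finite étale cover $X'$ of $X$ bimeromorphic to $B\to Y$, as in Theorem 0. Since $X'$ contains no rational curve, the map $B\dashrightarrow X'$ is holomorphic. It lifts to a proper modification
$$\mu:\widetilde B=\widetilde Y\times W\to\widetilde X .$$

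**6.1 The translations descend.** The fibres of $\mu$ are connected by chains of rational curves, because $\widetilde X$ is smooth. Every rational curve of $\widetilde B$ lies in a slice, since the pull-back of $\widetilde B\to\widetilde Y$ to $\mathbb P^1$ is the product $\mathbb P^1\times\mathbb C^g$. So the projection to $W$ descends to a continuous map on $\widetilde X$.

By hypothesis, $\mu$ contracts every connected compact analytic subset. Hence $W$ permutes the fibres of $\mu$, and acts continuously on $\widetilde X$ by biholomorphisms. This action is smooth, by the Bochner–Montgomery theorem. It is free and proper, because the map $\widetilde X\to W$ is equivariant.

The foliation by orbits is holomorphic where $\mu$ is an isomorphism, hence everywhere by continuity. So $\widetilde Y_1=\widetilde X/W$ is a complex manifold. The induced map $\nu:\widetilde Y\to\widetilde Y_1$ is a $\pi_1(Y)$-equivariant proper modification, and $\mu$ has the same fibres as $\nu\times\mathrm{id}_W$.

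**6.2 The new base.** The group $\pi_1(Y)$ acts properly on the simply connected manifold $\widetilde Y_1$. Suppose that some $\gamma\ne1$ has a fixed point. Then $\gamma$ has finite order, and $\widetilde Y_1/\langle\gamma\rangle$ is simply connected with quotient singularities. Its resolution $\widetilde Y/\langle\gamma\rangle$ is not simply connected. This is impossible, since resolving quotient singularities preserves the fundamental group [K93, 7.8].

So $Y_1=\widetilde Y_1/\pi_1(Y)$ is a compact manifold, and $Y\to Y_1$ is a modification. The holonomy descends to $Y_1$. So does the period map, which is constant on the fibres of $\nu$. Thus $B$ is the pull-back of a flat torus bundle $B_1\to Y_1$. The modifications $B\to B_1$ and $B\to X'$ have the same fibres, so $X'\cong B_1$.

Let $\omega$ be a Kähler form on $X'$. Integrating $\omega^{g+1}$ along the fibres gives a Kähler form on $Y_1$. As $Y_1$ is of general type, it is projective. It contains no rational curve, since such a curve would lift to a slice. Hence $K_{Y_1}$ is nef by Mori's theorem, and semiample by the base point free theorem. The exceptional locus of the map to the canonical model is covered by rational curves [Ka], so it is empty. Therefore $K_{Y_1}$ is ample. $\square$
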